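\documentclass[leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\i}{\mathrm{i}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ot}{\otimes}
\newcommand{\co}{\colon}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\ld}{ldef}
\DeclareMathOperator{\rd}{rdef}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{Tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
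\title{\bfseries Isomorphisms between noncommutative $\L^p$-spaces\\ of type III von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify up to Banach space isomorphism the noncommutative $\L^p$-spaces, $1<p<\infty$, $p\neq2$, of all type III von Neumann algebras with separable predual, without any injectivity assumption. Two such spaces are isomorphic if and only if each algebra embeds with a normal conditional expectation in a corner of the direct sum of the other one and its opposite. We obtain a similar classification up to complete isomorphism. It includes $p=1$ and removes the hyperfiniteness assumption from a theorem of Haagerup and Musat. The proofs combine ergodic averaging, a lifting by change of density and a random walk whose steps almost commute with the density of a state.
\end{abstract}

\tableofcontents

\section{Introduction}

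A basic problem in the geometry of noncommutative $\L^p$-spaces is to determine what the Banach space $\L^p(\cM)$, $p\neq2$, remembers of the von Neumann algebra $\cM$. Up to isometry, it remembers exactly the Jordan structure \cite{She05}. The isomorphic theory is much less rigid, see the survey \cite{PiX03}.

Haagerup, Rosenthal and Sukochev \cite{HRS03} proved that the separable infinite-dimensional $\L^p$-spaces of hyperfinite semifinite algebras form thirteen isomorphism classes. They also showed that the Powers factors and the Araki--Woods factor $R_\infty$ have completely isomorphic $\L^p$-spaces, and they asked whether preduals distinguish type III from type $\mathrm{II}_\infty$. Haagerup and Musat \cite{HaM09} then proved that two properly infinite \emph{hyperfinite} algebras have completely isomorphic preduals if and only if each embeds in the other with a normal conditional expectation.

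Recently, Huang and Sukochev \cite{HuS26} showed that the $\L^p$-spaces of a type III algebra and of a semifinite algebra are never isomorphic. Gao, Huang and Zhu \cite{GHZ26} studied Banach isomorphisms between the $\L^p$-spaces of hyperfinite type III algebras by means of the flow of weights. For non-injective type III algebras, such as the free Araki--Woods factors, we know of no earlier criterion, even for complete isomorphisms.

The aim of this paper is to solve the isomorphism problem for all type III algebras with separable predual. The argument only needs the algebras to be properly infinite. We write $\cM\preceq\cN$ if there exist a projection $e\in\cN$, a normal injective unital $*$-homomorphism $\pi\co\cM\to e\cN e$ and a normal faithful conditional expectation from $e\cN e$ onto $\pi(\cM)$. Our main result says that an isomorphic embedding can exist only for this algebraic reason.

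\begin{thm}\label{th-embed}
Let $\cM$ and $\cN$ be von Neumann algebras of type $\mathrm{III}$, or more generally properly infinite, where $\cM$ has separable predual. Suppose $2<p<\infty$.
\begin{enumerate}
\item $\L^p(\cM)$ is completely isomorphic to a subspace of $\L^p(\cN)$ if and only if $\cM\preceq\cN$.
\item $\L^p(\cM)$ is isomorphic to a subspace of $\L^p(\cN)$ if and only if $\cM\preceq\cN\oplus\cN^\op$.
\end{enumerate}
\end{thm}

The subspace is not assumed to be complemented. We deduce the following classification.

\begin{thm}\label{th-class}
Let $\cM$ and $\cN$ be von Neumann algebras of type $\mathrm{III}$, or more generally properly infinite, with separable preduals. Suppose $1\leq p<\infty$ with $p\neq2$.
\begin{enumerate}
\item $\L^p(\cM)$ and $\L^p(\cN)$ are completely isomorphic if and only if $\cM\preceq\cN$ and $\cN\preceq\cM$.
\item If $p>1$, they are isomorphic as Banach spaces if and only if $\cM\preceq\cN\oplus\cN^\op$ and $\cN\preceq\cM\oplus\cM^\op$.
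\end{enumerate}
\end{thm}

In particular, the answer does not depend on $p$ in these ranges. Moreover, for $1<p<\infty$, $p\neq2$, the Banach space $\L^p(\cM)$ determines whether a type III factor $\cM$ is injective (Corollary \ref{cor-inj}).

\paragraph{Approach of the paper}
Our argument has points in common with the scheme used by Arhancet \cite{Arh19} to describe contractively decomposable projections. There, ergodic averaging improves the maps under study, their fixed positive elements serve as densities, and a change of density, which goes back to \cite{JRX05}, lifts everything to the level $p=\infty$. Here we average the kernels $T(\xi)^*T(\eta)$ and $T(\xi)T(\eta)^*$ of an embedding $T$ under left and right multiplications. If the averaged kernels are invariant, then the lifting is a $*$-homomorphism compatible with the modular groups.

The difficulty is to obtain invariance, since without amenability Ces\`aro averages only give harmonic kernels. For groups and for $\mathrm{II}_1$ factors, harmonicity on both sides can replace amenability. This is the double ergodicity of Kaimanovich \cite{Kai03} and of Das and Peterson \cite{DaP22}, and it depends on moving random unitaries across a central vector. A type III algebra has no such vector.

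We therefore couple the algebra to a finite-dimensional ``clock'' depending on a large integer $J$. A given unitary becomes a block of relative size $1/J$ in a larger unitary, which commutes with a density up to an error $1/J$. Along a random walk with a new clock at each step, these errors add in quadrature, so we can take $o(J^2)$ steps. By uniform convexity, $J^\beta$ steps, for some $\beta<2$, already force almost invariance on the small block. The clock is inspired by Haagerup's reduction method \cite{HJX10} and by coherent energy reservoirs in quantum thermodynamics \cite{Abe14}.

\paragraph{Structure of the paper}
Section \ref{sec-prelim} collects the facts that we quote. Section \ref{sec-av} introduces the averaging operations and the lifting. We construct the clock in Section \ref{sec-clock} and prove our ergodic theorem in Section \ref{sec-erg}. Sections \ref{sec-cb} and \ref{sec-ban} contain the two parts of Theorem \ref{th-embed}. We prove Theorem \ref{th-class} and give applications in Section \ref{sec-class}. Section \ref{sec-open} lists some questions.

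\section{Preliminaries on Haagerup noncommutative $\L^p$-spaces}\label{sec-prelim}

We refer to \cite{Ter81}, \cite{PiX03} and \cite{HJX10} for Haagerup $\L^p$-spaces. Until the end of Section \ref{sec-ban}, we fix
\[
2<p<\infty,\qquad r=\frac p2,\qquad q=\max\{2,r\},
\]
a free ultrafilter $\cU$ on $\mathbb N$, and a von Neumann algebra $\cM$ with separable predual equipped with a normal faithful state $\varphi$ with density $D_\varphi$. We put $k=D_\varphi^{1/p}$. The space $\L^p(\cM)$ is separable and $\cM k$ is dense in it. If a bounded net $(x_j)$ of $\cM$ converges strongly to $x$, then $x_j\xi\to x\xi$ in norm for any $\xi\in\L^p(\cM)$ \cite[Lemma 2.3]{Jun02}. For any von Neumann algebra $\cN$, we let $\cN_\infty=\B(\ell^2)\overline\ot\cN$.

\paragraph{Modular theory}
Let $\sigma$ be the modular group of $\varphi$. The entire analytic elements form a $*$-algebra, and each selfadjoint element of $\cM$ is a strong limit of a bounded sequence of selfadjoint analytic elements. If $x$ is analytic, then
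\begin{equation}\label{eq-mod}
kx=\sigma_{-\i/p}(x)k.
\end{equation}
By Takesaki's theorem \cite{Tak72}, a von Neumann subalgebra which is globally invariant under the modular group of a normal faithful positive form is the range of a normal faithful conditional expectation. If $\cM\preceq\cN$, then for any $1\leq s<\infty$ the space $\L^s(\cM)$ is completely isometric to the range of a completely contractive projection on $\L^s(\cN)$, see \cite{JuX03}.

\paragraph{Matrices}
Rectangular matrices over $\L^p(\cM)$ are normed as elements of $\L^p(\cM_\infty)$, and linear maps act on them entrywise. A map $T\co\L^p(\cM)\to\L^p(\cN)$ is a complete contraction if and only if $\norm{T(X)}_p\leq\norm X_p$ for all finite matrices $X$ \cite{Pis98}. If in addition $\norm{T(X)}_p\geq\kappa\norm X_p$ for all $X$, where $\kappa>0$, we call $T$ a \emph{$\kappa$-embedding}.

A \emph{matrix density} is an invertible positive diagonal matrix $\zeta=\diag(\zeta_1,\dots,\zeta_n)$ with $\sum_l\zeta_l^p=1$. The map
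\begin{equation}\label{eq-E}
E_\zeta\co\L^r(\M_n(\cN))\to\L^r(\cN),\qquad E_\zeta(y)=\sum_l\zeta_l^{p-2}y_{ll}
\end{equation}
is contractive, since it is the adjoint of the isometry $x\mapsto\zeta^{p-2}\ot x$. As $E_\zeta(\zeta^2\ot x)=x$, the map $y\mapsto\zeta^2\ot E_\zeta(y)$ is a contractive projection.

There is a surjective linear isometry $x\mapsto x^\op$ from $\L^p(\cN)$ onto $\L^p(\cN^\op)$. It satisfies $\norm{[x_{ij}^\op]}_p=\norm{[x_{ji}]}_p$.

\paragraph{Convexity and smoothness}
The Clarkson and Ball--Carlen--Lieb inequalities \cite[Section 5]{PiX03} give, with $\gamma_0=\min\{1,r-1\}$,
\begin{align}
\norm x_r^q+\gamma_0\norm z_r^q&\leq\tfrac12\big(\norm{x+z}_r^q+\norm{x-z}_r^q\big),\label{eq-conv}\\
\Big(\tfrac12\big(\norm{x+z}_p^p+\norm{x-z}_p^p\big)\Big)^{2/p}&\leq\norm x_p^2+(p-1)\norm z_p^2.\label{eq-smooth}
\end{align}
Let $P$ be a contractive projection on $\L^r(\cN)$. Apply \eqref{eq-conv} to $x=\frac12(y+Py)$ and $z=\frac12(y-Py)$, and note that $\norm{Py}_r=\norm{Px}_r\leq\norm x_r$. With $\gamma=2^{1-q}\gamma_0$, we obtain
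\begin{equation}\label{eq-gain}
\norm{Py}_r^q+\gamma\norm{y-Py}_r^q\leq\norm y_r^q.
\end{equation}
We also need the generalized Powers--St{\o}rmer inequality \cite[Appendix]{HiN89}:
\begin{equation}\label{eq-PS}
\norm{x^{1/2}-y^{1/2}}_p^2\leq\norm{x-y}_r,\qquad x,y\in\L^r(\cN)_+.
\end{equation}

\paragraph{Khintchine inequalities}
For a finite family $x=(x_i)$ in $\L^p(\cN)$, let $\norm x_{\mathrm{rc}}$ be the maximum of $\norm{\sum x_i^*x_i}_r^{1/2}$ and $\norm{\sum x_ix_i^*}_r^{1/2}$. For independent random signs $\eps_i$, we have \cite{LuP86}, \cite{HJX10}
\begin{equation}\label{eq-K1}
\norm x_{\mathrm{rc}}\leq\Big(\mathbb E\Big\|\sum_i\eps_ix_i\Big\|_p^p\Big)^{1/p}\leq B_p\norm x_{\mathrm{rc}}.
\end{equation}
Applying this twice, as in \cite{HaP93}, gives for a doubly indexed family
\begin{equation}\label{eq-K2}
\norm{[x_{ij}]}_p\leq\Big(\mathbb E\Big\|\sum_{i,j}\eps_i\eps_j'x_{ij}\Big\|_p^p\Big)^{1/p}
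\leq2B_p^2\max\big\{\norm x_{\mathrm{rc}},\norm{[x_{ij}]}_p,\norm{[x_{ji}]}_p\big\}.
\end{equation}

\section{Averages and liftings of maps}\label{sec-av}

\paragraph{Kernels}
The left and right kernels of a bounded map $T\co\L^p(\cM)\to\L^p(\cN)$ are
\[
\Phi_T(\xi,\eta)=T(\xi)^*T(\eta)\quad\text{and}\quad\Psi_T(\xi,\eta)=T(\xi)T(\eta)^*.
\]
We extend a left kernel to matrices by $\Phi(X,Y)_{jl}=\sum_i\Phi(X_{ij},Y_{il})$, so that $\norm{\Phi_T(X,X)}_r=\norm{T(X)}_p^2$. If $T$ is a complete contraction, then
\begin{equation}\label{eq-lip}
\norm{\Phi_T(X,X)-\Phi_T(Y,Y)}_r\leq(\norm X_p+\norm Y_p)\norm{X-Y}_p.
\end{equation}
Passing from $T$ to $T^\circ(\xi)=T(\xi^*)^*$ exchanges left and right. Hence each statement below has a mirror version.

\begin{lemma}\label{lem-fact}
Let $\Phi\co\L^p(\cM)\times\L^p(\cM)\to\L^r(\cN)$ be a bounded sesquilinear map such that $\Phi(X,X)\geq0$ for any finite matrix $X$. Then there exists a bounded map $V\co\L^p(\cM)\to\L^p(\cN_\infty)$ with $\Phi_V=e_{11}\ot\Phi$.
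\end{lemma}

\begin{proof}
Choose a sequence $(\xi_j)$ with dense span and $\sum\norm{\xi_j}_p<\infty$. Then $D=\sum_{j,l}e_{jl}\ot\Phi(\xi_j,\xi_l)$ is a positive element of $\L^r(\cN_\infty)$. The elements $v_j=D^{1/2}(e_{j1}\ot1)$ satisfy $v_j^*v_l=e_{11}\ot\Phi(\xi_j,\xi_l)$. Therefore $\xi_j\mapsto v_j$ extends to a well-defined bounded linear map with the required kernel.
\end{proof}

We will omit the factor $e_{11}$, and we identify $(\cN_\infty)_\infty$ with $\cN_\infty$.

\paragraph{Columns and rows}
A \emph{column} is a finite family $a=(a_i)$ in $\cM$ with $\sum a_i^*a_i=1$. We let $T_a(\xi)$ be the column matrix with entries $T(a_i\xi)$. Thus
\[
\Phi_{T_a}(\xi,\eta)=\sum_i\Phi_T(a_i\xi,a_i\eta).
\]
The product of two columns is $ac=(a_ic_j)_{i,j}$, and $(T_a)_c=T_{ac}$ up to the order of the entries. The set of kernels $\Phi_{T_a}$ is convex, as we see by concatenating columns with weights. Left multiplication by a column is isometric on matrices. So if $T$ is a complete contraction or a $\kappa$-embedding, then so is $T_a$.

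Symmetrically, a \emph{row} is a finite family $b=(b_j)$ with $\sum b_jb_j^*=1$, and $T^b(\xi)$ is the row matrix with entries $T(\xi b_j)$.

\begin{lemma}\label{lem-lim}
Let $T\co\L^p(\cM)\to\L^p(\cN)$ be a complete contraction and let $(a^{(n)})$ be a sequence of columns. There exists a complete contraction $V\co\L^p(\cM)\to\L^p(\cN_\infty)$ such that $\Phi_V$ is the pointwise weak limit along $\cU$ of the kernels $\Phi_{T_{a^{(n)}}}$. If $T$ is a $\kappa$-embedding, then so is $V$.
\end{lemma}

\begin{proof}
The limit exists since $\L^r(\cN)$ is reflexive, and Lemma \ref{lem-fact} provides $V$. By Mazur's theorem, $\Phi_V(X,X)$ belongs to the \emph{norm} closure of the convex set of all $\Phi_{T_a}(X,X)$. Hence both the upper and the lower estimates pass to $V$.
\end{proof}

\paragraph{Defects}
For a finite set $F\subset\cM\times\L^p(\cM)\times\L^p(\cM)$, we define the left and right defects of $T$ by
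\begin{align*}
\ld_F(T)&=\max_{(x,\xi,\eta)\in F}\norm{\Phi_T(x\xi,\eta)-\Phi_T(\xi,x^*\eta)}_r,\\
\rd_F(T)&=\max_{(x,\xi,\eta)\in F}\norm{\Psi_T(\xi x,\eta)-\Psi_T(\xi,\eta x^*)}_r.
\end{align*}
A sequence $(S_n)$ of complete contractions, possibly with different targets, is \emph{asymptotically left invariant} if $\ld_F(S_n)\to0$ for all $F$. By separability, we can fix an increasing sequence $(F_n)$ of finite sets such that the condition $\ld_{F_n}(S_n)\to0$ implies asymptotic left invariance, and similarly on the right.

\paragraph{Mixed rows}
A \emph{mixed row} is a pair $\rho=(\zeta,w)$, where $\zeta\in\M_n$ is a matrix density and $w\in\M_n(\cM)$ is unitary. If $T$ is a complete contraction, then so is the map
\[
T^\rho(\xi)=T\big((\zeta\ot\xi)w\big).
\]
This operation commutes with $T\mapsto T_a$, and the left kernel of $T^\rho$ depends only on $\Phi_T$. As far as right defects are concerned, mixed rows can be replaced by rows.

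\begin{lemma}\label{lem-trace}
For any mixed row $\rho$ and any row $b$, there exists a row $b'$ such that $\rd_F(T^{b'})\leq\rd_F((T^\rho)^b)$ for all $T$ and $F$.
\end{lemma}

\begin{proof}
The family $b'=(\zeta_i^{p/2}b_jw_{il})_{i,j,l}$ is a row, and $\Psi_{T^{b'}}=E_\zeta\circ\Psi_{(T^\rho)^b}$ by \eqref{eq-E}.
\end{proof}

The next lemma is an analogue of the change of density, in the form that we need.

\begin{lemma}\label{lem-lift}
Let $G$ be a group of unitaries of $\cM$ with linear span $\mathcal A$. Let $V\co\L^p(\cM)\to\L^p(\cN)$ be a bounded map with $\Phi_V(u\xi,u\eta)=\Phi_V(\xi,\eta)$ for all $u\in G$ and all $\xi,\eta$. Then there exists a $*$-homomorphism $\pi\co\mathcal A\to\cN$ such that $V(x\xi)=\pi(x)V(\xi)$. If $\mathcal A=\cM$, then $\pi$ is normal.
\end{lemma}

\begin{proof}
Let $f\in\cN$ be the supremum of the left supports of the elements $V(\xi)$, and take $(\xi_j)$ as in the proof of Lemma \ref{lem-fact}. For $u\in G$, put $X_u=\sum_je_{1j}\ot V(u\xi_j)$. All these elements have the same modulus and have left support $e_{11}\ot f$. Their polar decompositions give a unitary $\pi(u)\in f\cN f$ with $X_u=(e_{11}\ot\pi(u))X_1$. So $V(u\xi)=\pi(u)V(\xi)$ for all $\xi$.

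An element $y\in f\cN f$ is determined by the products $yV(\xi)$. Hence $\pi$ extends to a homomorphism on $\mathcal A$, which preserves adjoints since each $\pi(u)$ is unitary. Finally, suppose that $\mathcal A=\cM$ and $x_j\downarrow0$. Then $\pi(x_j)V(\xi)=V(x_j\xi)\to0$ for all $\xi$, so $\pi(x_j)\downarrow0$.
\end{proof}

\section{Unitaries which almost commute with a density}\label{sec-clock}

We write $k_m=1_m\ot k$. In the following result, the essential point is that the double commutator is of order $J^{-2}$.

\begin{prop}\label{prop-clock}
Let $g\in\M_m(\cM)$ be unitary and let $\eps>0$. There exists a constant $C$ such that for any integer $J\geq1$ we can find a matrix density $\zeta\in\M_n$, a selfadjoint element $H\in\M_n(\cM)$ and a scalar isometry $v\in\M_{n,m}$ satisfying
\begin{enumerate}
\item $\norm{\zeta^{-1}}_\infty\leq CJ^{1/p}$,
\item $\norm{[H,\zeta\ot k]}_p\leq CJ^{-1}$ and $\norm{[H,[H,\zeta\ot k]]}_p\leq CJ^{-2}$,
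\item $\norm{(\e^{\i H}v-vg)k_m}_p\leq\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat $m=1$. Indeed, we can then apply the result to $\M_m(\cM)$ with $m^{-1/p}k_m$ in place of $k$, and use $\zeta\ot m^{-1/p}1_m$ and $v\ot1_m$. Write $g=\e^{\i h}$ with $h$ selfadjoint. A strong approximation of $h$ changes $gk$ as little as we wish, so we may assume that $h$ is analytic.

We fix an integer $L\geq1$, which will be chosen at the end in terms of $h$ and $\eps$. The symbols $O(\cdot)$ refer to the operator norm, with constants depending only on $h$, $L$ and $p$.

\emph{Construction.} Identify $\ell^2(\mathbb Z)$ with $\L^2([-\pi,\pi],\frac{\mathrm d\theta}{2\pi})$ by Fourier series. Let $m_\psi$ denote multiplication by a function $\psi$, and let $Z=m_{\e^{\i\theta}}$ be the shift. Let $\Pi\in\B(\ell^2(\mathbb Z))\overline\ot\cM$ be multiplication by $\theta\mapsto\sigma_{J\theta}(h)$. It is selfadjoint, has norm $\norm h$ and commutes with each $m_\psi$.

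Choose a $1$-Lipschitz function $f\co\mathbb R\to[0,1]$ equal to $1$ on $[-L,L]$ and to $0$ outside $[-L-1,L+1]$. Put $\Lambda=\diag(f(j/J))_{j\in\mathbb Z}$ and
\[
H_\psi=\Lambda m_\psi\Pi\Lambda,\qquad H=H_\phi,\qquad\text{where }\phi(\theta)=\frac{1+\cos\theta}2.
\]
These are matrices over $\cM$ indexed by $I=\{j:|j|\leq(L+1)J\}$, and $H$ is selfadjoint. Let $\eta=\frac1{pJ}$, and let $\zeta$ be the matrix density whose entries are proportional to $\e^{-j\eta}$, $j\in I$. Then $\zeta_j^p\geq\e^{-2(L+1)}/|I|$, which gives the first assertion.

\emph{Commutators.} We have $\norm{[Z,\Lambda]}\leq1/J$. If $\psi$ is $\phi$ or its derivative $\phi'$, then $m_\psi$ is a linear combination of $1,Z,Z^*$. Hence $H_\psi=m_\psi\Lambda\Pi\Lambda+O(J^{-1})$ and $[m_\psi,\Lambda\Pi\Lambda]=O(J^{-1})$. It follows that
\begin{equation}\label{eq-comm}
[H_{\phi'},H]=O(J^{-1}).
\end{equation}
The entries of $H$ are $H_{jl}=f(j/J)f(l/J)h_{j-l}$, where
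\[
h_\nu=\frac1{2\pi}\int_{-\pi}^\pi\phi(\theta)\sigma_{J\theta}(h)\e^{-\i\nu\theta}\,\mathrm d\theta.
\]
Put $K=\zeta\ot k$. By \eqref{eq-mod}, we have $KH=\tilde HK$, where $\tilde H$ is obtained from $H$ by replacing $h_\nu$ with
\[
\e^{-\nu\eta}\sigma_{-\i/p}(h_\nu)=\frac1{2\pi}\int_{-\pi-\i\eta}^{\pi-\i\eta}\phi(z+\i\eta)\sigma_{Jz}(h)\e^{-\i\nu z}\,\mathrm dz.
\]
We move the contour to $[-\pi,\pi]$. The two vertical segments have length $\eta$. On them, $|\phi(z+\i\eta)|\leq\eta^2$, because $\phi$ has a double zero at $\pm\pi$. Moreover, $\norm{\sigma_{Jz}(h)}\leq\sup_{0\leq t\leq1/p}\norm{\sigma_{-\i t}(h)}$, and $|\e^{-\i\nu z}|\leq\e^{2(L+1)/p}$ for $\nu\in I-I$. So these segments contribute $O(J^{-3})$ to each entry. Since $|I|=O(J)$, we obtain
\[
\tilde H=H_{\phi(\cdot+\i\eta)}+O(J^{-2})=H+\i\eta H_{\phi'}+O(J^{-2}).
\]
Thus $\Delta=\tilde H-H$ is $O(J^{-1})$, and $[\Delta,H]=O(J^{-2})$ by \eqref{eq-comm}. The second assertion follows from the identities
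\[
[K,H]=\Delta K\quad\text{and}\quad[[K,H],H]=\big([\Delta,H]+\Delta^2\big)K.
\]

\emph{The block.} Let $v\in\ell^2(I)$ be the unit vector proportional to $((LJ-|j|)_+)_j$. Then $\Lambda v=v$ and $\norm{(Z-1)v}\leq\sqrt3/(LJ)$. Since $h$ is analytic, there is a constant $C_h$ depending only on $h$ such that
\[
\norm{\phi(\theta)\sigma_{J\theta}(h)-h}\leq C_hJ|\e^{\i\theta}-1|,\qquad|\theta|\leq\pi.
\]
Consequently,
\[
\norm{Hv-vh}=\norm{\Lambda(m_\phi\Pi v-vh)}\leq C_hJ\norm{(Z-1)v}\leq\frac{\sqrt3\,C_h}L.
\]
We choose $L$ so that this is at most $\eps$. The formula $\e^{\i H}v-v\e^{\i h}=\i\int_0^1\e^{\i tH}(Hv-vh)\e^{\i(1-t)h}\,\mathrm dt$ then gives the third assertion.
\end{proof}

\section{An ergodic theorem for complete contractions}\label{sec-erg}

A $2\times2$ matrix trick reduces almost invariance to a condition on a single unitary.

\begin{lemma}\label{lem-test}
Consider a finite set $F$, a column $c$ and $\eps>0$. There exist a unitary $g\in\M_m(\cM)$ and $\delta>0$ such that any complete contraction $S$ with
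\begin{equation}\label{eq-test}
\norm{\Phi_S(gk_m,gk_m)-\Phi_S(k_m,k_m)}_r\leq\delta
\end{equation}
satisfies $\ld_F(S_c)\leq\eps$.
\end{lemma}

\begin{proof}
By density, we may assume that the elements of $F$ have the form $(x,yk,zk)$ with $y,z\in\cM$. Put $B(y,z)=\Phi_S(yk,zk)-\Phi_S(k,y^*zk)$. Then
\[
\Phi_{S_c}(xyk,zk)-\Phi_{S_c}(yk,x^*zk)=\sum_j\big(B(c_jxy,c_jz)-B(c_jy,c_jx^*z)\big).
\]
The unitaries span $\cM$. So it suffices to make $B(u,u')$ small for finitely many pairs of unitaries, which do not depend on $S$. For such a pair, the matrix
\[
g=\frac1{\sqrt2}\begin{bmatrix}u&u'\\1&-u^*u'\end{bmatrix}
\]
is unitary, and the $(1,2)$-entry of $\Phi_S(gk_2,gk_2)-\Phi_S(k_2,k_2)$ is $\frac12B(u,u')$. We take the direct sum of these matrices.
\end{proof}

The following theorem is the main step of the paper. The column $a$ does not depend on $T$.

\begin{thm}\label{th-erg}
Consider a finite set $F$, a column $c$ and $\eps>0$. There exist a column $a$ and a finite set $\mathcal R$ of mixed rows with the following property. For any von Neumann algebra $\cN$ and any complete contraction $T\co\L^p(\cM)\to\L^p(\cN)$, some $\rho\in\mathcal R$ satisfies $\ld_F((T_{ac})^\rho)\leq\eps$.
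\end{thm}

\begin{proof}
Let $g\in\M_m(\cM)$ and $\delta$ be given by Lemma \ref{lem-test}. Since $(T_{ac})^\rho=((T_a)^\rho)_c$, it suffices to obtain \eqref{eq-test} for $S=(T_a)^\rho$.

As $r>1$, we can fix $\beta$ with $q/r<\beta<2$. Let $J$ be a large integer and put $s=\lceil J^\beta\rceil$. Then
\begin{equation}\label{eq-scales}
J^{1/r}s^{-1/q}\to0\quad\text{and}\quad sJ^{-2}\to0\qquad\text{as }J\to\infty.
\end{equation}
In this proof, the constants in $O(\cdot)$ do not depend on $J$, $T$ or $\cN$.

Apply Proposition \ref{prop-clock} to $g$ with tolerance $\delta/(4m^{1/p})$, and denote its outputs by $\zeta_0,H,v_0$. We put
\[
U=\begin{bmatrix}\e^{\i H}&0\\0&\e^{-\i H}\end{bmatrix},\qquad
\zeta=2^{-1/p}\begin{bmatrix}\zeta_0&0\\0&\zeta_0\end{bmatrix},\qquad
v=\begin{bmatrix}v_0\\0\end{bmatrix}.
\]
Then $\zeta$ is a matrix density, whose entries we denote by $\zeta_1,\dots,\zeta_n$, and
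\begin{equation}\label{eq-clock}
\norm{\zeta^{-1}}_\infty^2=O(J^{1/r}),\qquad\norm{(Uv-vg)k_m}_p\leq\frac\delta{4m^{1/p}}.
\end{equation}
Define unitaries $w_j\in\M_n^{\ot j}\ot\cM$ by $w_0=1$ and $w_{j+1}=U(1_n\ot w_j)$. Here $U$ acts on the new first tensor factor and on $\cM$. We let
\[
\Xi_j=\zeta^{\ot j}\ot k\quad\text{and}\quad\mathcal R=\{(\zeta^{\ot j},w_j):0\leq j<s\}.
\]

\begin{lemma}\label{lem-transfer}
For $0\leq j\leq s$, we have $\norm{w_j\Xi_j-\Xi_jw_j}_p=O(\sqrt s\,J^{-1}+sJ^{-2})$.
\end{lemma}

\begin{proof}
Let $K=\zeta_0\ot k$ and $\chi(t)=\e^{-\i tH}K\e^{\i tH}$. Write $\chi(\pm1)=K\pm y+z$. By Proposition \ref{prop-clock}, we have $\norm{\chi'(t)}_p\leq CJ^{-1}$ and $\norm{\chi''(t)}_p\leq CJ^{-2}$. Hence $\norm y_p\leq CJ^{-1}$ and $\norm z_p\leq CJ^{-2}$.

The elements $R_j=w_j^*\Xi_jw_j-\Xi_j$ satisfy $R_0=0$ and
\[
R_{j+1}=2^{-1/p}\begin{bmatrix}\zeta_0\ot R_j+y_j+z_j&0\\0&\zeta_0\ot R_j-y_j+z_j\end{bmatrix}.
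\]
Here $y_j$ and $z_j$ are obtained from $y$ and $z$ by tensoring with $\zeta^{\ot j}$ and conjugating by $1\ot w_j$, so they have the same norms as $y$ and $z$. Decompose $R_j=R_j'+R_j''$, where $R_j'$ solves this recursion without the terms $z_j$ and $R_j''$ solves it without the terms $y_j$. By \eqref{eq-smooth},
\[
\norm{R_{j+1}'}_p^2\leq\norm{R_j'}_p^2+(p-1)\norm y_p^2,
\]
while $\norm{R_{j+1}''}_p\leq\norm{R_j''}_p+\norm z_p$. Therefore $\norm{R_j}_p\leq\sqrt{(p-1)j}\,\norm y_p+j\norm z_p$.
\end{proof}

Now we define $a$. The family $(\zeta_l^{p/2}U_{il})_{i,l}$ is a column. It acts on left kernels by
\[
\mathcal P\Phi(\xi,\eta)=\sum_{i,l}\zeta_l^p\,\Phi(U_{il}\xi,U_{il}\eta).
\]
Let $a$ be a column which implements the Ces\`aro average $\frac1s\sum_{i=0}^{s-1}\mathcal P^i$. Fix a complete contraction $T$ and put $\Phi=\Phi_{T_a}$. Each $\mathcal P^i\Phi_T$ is the kernel of a complete contraction. So for any matrix $X$,
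\begin{equation}\label{eq-harm}
\norm{\mathcal P\Phi(X,X)-\Phi(X,X)}_r\leq\frac2s\norm X_p^2.
\end{equation}
Let $X_j=w_j\Xi_j$ and $Y_j=\Phi(X_j,X_j)$. Then $X_{j+1}=U(\zeta\ot X_j)$, $\norm{X_j}_p=1$ and $\norm{Y_j}_r\leq1$.

\begin{lemma}\label{lem-step}
There exists $j<s$ such that $\norm{Y_{j+1}-\zeta^2\ot Y_j}_r=O(s^{-1/q})$.
\end{lemma}

\begin{proof}
The $l$-th diagonal block of $Y_{j+1}$ is $\zeta_l^2\sum_i\Phi(U_{il}X_j,U_{il}X_j)$. Hence $E_\zeta(Y_{j+1})=\mathcal P\Phi(X_j,X_j)$. Let $P$ be the contractive projection $y\mapsto\zeta^2\ot E_\zeta(y)$. By \eqref{eq-harm},
\[
\norm{PY_{j+1}-\zeta^2\ot Y_j}_r\leq\frac2s.
\]
With \eqref{eq-gain}, we deduce that
\[
\gamma\norm{Y_{j+1}-PY_{j+1}}_r^q\leq\norm{Y_{j+1}}_r^q-\norm{Y_j}_r^q+\frac{2q}s.
\]
The sum of the right-hand sides over $0\leq j<s$ is at most $1+2q$. So one of the left-hand sides is at most $(1+2q)/s$.
\end{proof}

Fix such an index $j$. Multiply $Y_{j+1}-\zeta^2\ot Y_j$ on the right by the scalar matrix $\zeta^{-1}v$, acting on the first tensor factor, and on the left by its adjoint. By \eqref{eq-clock},
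\[
\big\|\Phi\big(U(v\ot X_j),U(v\ot X_j)\big)-\Phi(v\ot X_j,v\ot X_j)\big\|_r=O(J^{1/r}s^{-1/q}).
\]
We make two replacements in this estimate, using \eqref{eq-lip}. First, we replace $X_j$ by $X=\Xi_jw_j$. By Lemma \ref{lem-transfer}, the cost is $O(\sqrt s\,J^{-1}+sJ^{-2})$.

Second, we replace $U(v\ot X)$ by $vg(1_m\ot X)$. Their difference is obtained from $(Uv-vg)k_m$ by tensoring with $\zeta^{\ot j}$ and multiplying on the right by a unitary. By \eqref{eq-clock}, the cost is at most $\delta/2$.

Since $v$ is a scalar isometry, we have $\Phi(vA,vA)=\Phi(A,A)$ for any matrix $A$. We arrive at
\begin{multline*}
\big\|\Phi\big(g(1_m\ot X),g(1_m\ot X)\big)-\Phi(1_m\ot X,1_m\ot X)\big\|_r\\
\leq\frac\delta2+O\big(J^{1/r}s^{-1/q}+\sqrt s\,J^{-1}+sJ^{-2}\big).
\end{multline*}
By \eqref{eq-scales}, we can choose $J$, independently of $T$, so that the right-hand side is at most $\delta$. For $\rho=(\zeta^{\ot j},w_j)$, the map $S=(T_a)^\rho$ satisfies $S(xk)=T_a(xX)$ for any $x\in\cM$. So we have obtained \eqref{eq-test}.
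\end{proof}

Once we have invariance on one side, no mixed operation is needed to reach it on the other side.

\begin{cor}\label{cor-other}
Let $(S_n)$ be an asymptotically left invariant sequence of complete contractions. For any finite set $F$ and any $\eps>0$, there exists a row $b$ such that $\limsup_n\rd_F(S_n^b)\leq\eps$.
\end{cor}

\begin{proof}
The mirror version of Theorem \ref{th-erg} gives a row $b$ and finitely many pairs $(\zeta,w)$ such that, for each $n$, one of the maps
\[
Q_n(\xi)=S_n^b\big(w(\zeta\ot\xi)\big)
\]
has right defect at most $\eps$ on $F$. So it suffices to prove that $\rd_F(Q_n)-\rd_F(S_n^b)\to0$ for each fixed pair $(\zeta,w)$.

For $(x,\xi,\eta)\in F$, consider the $1\times2$ matrices $X=(\xi x,\xi)$ and $Y=(\eta,-\eta x^*)$. The right defect of a map $S$ at this triple is
\begin{equation}\label{eq-moduli}
\norm{S(X)S(Y)^*}_r=\big\||S(X)|\,|S(Y)|\big\|_r.
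\end{equation}
The sequence $(S_n^b)$ is asymptotically left invariant and $\sum_iw_{il}^*w_{il'}=\delta_{ll'}$. Computing entry by entry, we see that
\[
\big\||Q_n(X)|^2-\zeta^2\ot|S_n^b(X)|^2\big\|_r\to0.
\]
By \eqref{eq-PS}, it follows that $\big\||Q_n(X)|-\zeta\ot|S_n^b(X)|\big\|_p\to0$. The same holds for $Y$. Since $\norm{\zeta^2}_r=1$, the conclusion follows from \eqref{eq-moduli}.
\end{proof}

\section{Completely isomorphic embeddings}\label{sec-cb}

\begin{thm}\label{th-cb}
Let $\cN$ be a von Neumann algebra. If there exists a $\kappa$-embedding $T\co\L^p(\cM)\to\L^p(\cN)$, then $\cM\preceq\cN_\infty$.
\end{thm}

\begin{proof}
We first improve $T$ by averaging.

\begin{lemma}\label{lem-W}
There exists a $\kappa$-embedding $W\co\L^p(\cM)\to\L^p(\cN_\infty)$ whose right defects all vanish.
\end{lemma}

\begin{proof}
Let $c^{(0)}=(1)$. Inductively, let $a^{(n)}$ be the column given by Theorem \ref{th-erg} for $F_n$, $c^{(n-1)}$ and $\eps=1/n$, and put $c^{(n)}=a^{(n)}c^{(n-1)}$.

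Let $V$ be the $\kappa$-embedding obtained from $T$ and the sequence $(c^{(m)})_m$ by Lemma \ref{lem-lim}. Similarly, let $V_n$ be obtained from $T$ and the sequence $(a^{(m)}\cdots a^{(n+1)})_{m>n}$. Then $V$ and $(V_n)_{c^{(n)}}$ have the same left kernel. Theorem \ref{th-erg}, applied to $V_n$, therefore gives a mixed row $\rho_n$ with $\ld_{F_n}(V^{\rho_n})\leq1/n$.

So the sequence $(V^{\rho_n})$ is asymptotically left invariant. By Corollary \ref{cor-other} and Lemma \ref{lem-trace}, for each $n$ there is a row $b^{(n)}$ with $\rd_{F_n}(V^{b^{(n)}})\leq1/n$. We obtain $W$ by applying the mirror version of Lemma \ref{lem-lim} to $V$ and these rows.
\end{proof}

By the mirror version of Lemma \ref{lem-lift}, there exists a normal $*$-homomorphism $\pi\co\cM\to\cN_\infty$ with $W(\xi x)=W(\xi)\pi(x)$. The mirror version of Corollary \ref{cor-other}, applied to the constant sequence $W$, gives columns $d^{(n)}$ such that $(W_{d^{(n)}})$ is asymptotically left invariant. Let $\Phi$ be the pointwise weak limit along $\cU$ of the left kernels of these maps. It takes values in $\L^r(\cN_\infty)$ and satisfies
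\begin{equation}\label{eq-final}
\Phi(x\xi,\eta)=\Phi(\xi,x^*\eta),\qquad
\Phi(\xi x,\eta y)=\pi(x)^*\Phi(\xi,\eta)\pi(y),\qquad
\norm{\Phi(\xi,\xi)}_r\geq\kappa^2\norm\xi_p^2.
\end{equation}
The last inequality comes from Lemma \ref{lem-lim}.

We take $h=\Phi(k,k)\geq0$ as our new density. Let $x\in\cM$ be analytic, and put $x'=\sigma_{-\i/p}(x)$ and $x''=\sigma_{-\i/r}(x)$. By \eqref{eq-mod}, we have $kx=x'k$ and $(x')^*k=k(x'')^*$. Hence
\begin{equation}\label{eq-inter}
h\pi(x)=\Phi(k,x'k)=\Phi\big(k(x'')^*,k\big)=\pi\big(\sigma_{-\i/r}(x)\big)h.
\end{equation}
Let $e$ be the support of $h$. By \eqref{eq-inter}, we have $e\pi(x)(1-e)=0$ for all analytic $x$. So $e$ commutes with $\pi(\cM)$. Also $e\leq\pi(1)$ by \eqref{eq-final}. Thus $\pi_e=\pi(\cdot)e$ is a normal unital $*$-homomorphism into $e\cN_\infty e$. It is injective: if $\pi_e(x)=0$, then $\Phi(kx,kx)=\pi(x)^*h\pi(x)=0$, so $kx=0$ by \eqref{eq-final}, and $x=0$.

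\begin{lemma}\label{lem-modular}
For any $x\in\cM$ and any $t\in\mathbb R$, we have $h^{\i rt}\pi_e(x)h^{-\i rt}=\pi_e(\sigma_t(x))$.
\end{lemma}

\begin{proof}
We may assume that $x$ is analytic. In the crossed product with which $h$ is affiliated, let $e_n$ be the spectral projection of $h$ for $[1/n,n]$. The function
\[
A(z)=(h^{-\i rz}e_n)\,\pi(\sigma_z(x))\,(h^{\i rz}e_n)
\]
is entire and bounded on horizontal strips. Relation \eqref{eq-inter} for $\sigma_z(x)$ gives $A(z-\i/r)=A(z)$. So $A$ is bounded, hence constant. We let $n\to\infty$ in the equality $A(t)=A(0)$.
\end{proof}

The modular group of the normal faithful positive form $\tr(h^r\cdot)$ on $e\cN_\infty e$ is implemented by $h^{\i rt}$. By Lemma \ref{lem-modular}, it leaves $\pi_e(\cM)$ globally invariant. Takesaki's theorem provides the conditional expectation.
\end{proof}

If $\cN$ is properly infinite, then $\cN_\infty\cong\cN$. This proves the ``only if'' part of Theorem \ref{th-embed}(1). The ``if'' part was recalled in Section \ref{sec-prelim}.

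\section{Isomorphic embeddings}\label{sec-ban}

Averaging over an amenable group of unitaries is a classical way to gain complete boundedness, see for instance \cite{ChS94}. Here we must also keep a lower estimate, and this is the role of the Khintchine inequalities.

\begin{prop}\label{prop-ban}
Suppose that $\cM$ is properly infinite and that $\L^p(\cM)$ is isomorphic to a subspace of $\L^p(\cN)$. Then for some $\kappa>0$ there exists a $\kappa$-embedding of $\L^p(\cM)$ into $\L^p((\cN\oplus\cN^\op)_\infty)$.
\end{prop}

\begin{proof}
Since $\cM\cong\cM_\infty$, there is a map $T_0\co\L^p(\cM_\infty)\to\L^p(\cN)$ with $\kappa_0\norm x_p\leq\norm{T_0(x)}_p\leq\norm x_p$ for some $\kappa_0>0$. Put $T(x)=(T_0(x),T_0(x)^\op)$ and $\kappa_1=\kappa_0/(2B_p^2)$.

Let $G_n\subset\B(\ell^2)$ be the group of signed permutations of the first $n$ basis vectors, and let $\nu_n$ be its uniform probability measure. The span $\mathcal A$ of $G=\bigcup_nG_n$ contains all the matrix units $e_{ij}$. Let $\mathcal C_m$ be the convex hull of $\{\nu_n:n\geq m\}$.

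Let $x$ be a nonzero finite matrix over $\L^p(\cM)$. We claim that for $m$ large enough,
\begin{equation}\label{eq-box}
\Big\|\big[\sqrt{\alpha(u)\beta(w)}\,T(uxw)\big]_{u,w\in G}\Big\|_p\geq\kappa_1\norm x_p,\qquad\alpha,\beta\in\mathcal C_m.
\end{equation}
Put $x_{uw}=\sqrt{\alpha(u)\beta(w)}\,uxw$. The matrix $[x_{uw}]$ is obtained by multiplying $x$ by an isometry and a co-isometry, so its norm is $\norm x_p$. For a finite matrix $y$ over $\L^r(\cM)$ and $n$ large, we have
\[
\sum_u\nu_n(u)uyu^*=\frac1n1_n\ot\sum_iy_{ii},
\]
and the norm of this element is $O(n^{1/r-1})$. Taking $y=xx^*$ and $y=x^*x$, we see that $\norm{(x_{uw})}_{\mathrm{rc}}\to0$ as $m\to\infty$, uniformly in $\alpha,\beta\in\mathcal C_m$. By \eqref{eq-K1}, the same is true of $\norm{(T_0x_{uw})}_{\mathrm{rc}}$. On the other hand, \eqref{eq-K2} gives
\[
\kappa_1\norm x_p\leq\max\big\{\norm{(T_0x_{uw})}_{\mathrm{rc}},\ \norm{[T_0x_{uw}]_{u,w}}_p,\ \norm{[T_0x_{uw}]_{w,u}}_p\big\}.
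\]
The last two norms are at most $\norm{[Tx_{uw}]_{u,w}}_p$. This proves \eqref{eq-box}.

Define, as a weak limit,
\[
\Phi(x,y)=\lim_\cU\sum_u\nu_n(u)T(ux)^*T(uy).
\]
This kernel is invariant under left multiplication by $G$. By Lemmas \ref{lem-fact} and \ref{lem-lift}, we have $\Phi=\Phi_V$ and $V(ax)=\pi(a)V(x)$ for a $*$-homomorphism $\pi$ defined on $\mathcal A$. Next, define
\[
\Psi(x,y)=\lim_\cU\sum_w\nu_n(w)V(xw)V(yw)^*.
\]
Then $\norm{\Psi(x,x)}_r\leq4\norm x_p^2$, and for $a,b\in\mathcal A$ we have
\begin{equation}\label{eq-Psi}
\Psi(xa,y)=\Psi(x,ya^*),\qquad\Psi(ax,by)=\pi(a)\Psi(x,y)\pi(b)^*.
\end{equation}
Take $x$ and $m$ as in \eqref{eq-box}. For $\beta\in\mathcal C_m$, we have
\[
\Big\|\sum_w\beta(w)V(xw)V(xw)^*\Big\|_r=\Big\|\big[\sqrt{\beta(w)\beta(w')}\,\Phi(xw,xw')\big]_{w,w'}\Big\|_r\geq\kappa_1^2\norm x_p^2.
\]
Indeed, if $A_\alpha$ is the matrix in \eqref{eq-box}, then the middle matrix is the weak limit of $A_{\nu_n}^*A_{\nu_n}$. As $\alpha\mapsto A_\alpha^*A_\alpha$ is affine, Mazur's theorem applies. A second use of Mazur's theorem, now in $\beta$, gives $\norm{\Psi(x,x)}_r\geq\kappa_1^2\norm x_p^2$.

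By the mirror version of Lemma \ref{lem-fact}, there is a map $S$ on $\L^p(\cM)$ whose right kernel is $(\xi,\eta)\mapsto\Psi(e_{11}\ot\xi,e_{11}\ot\eta)$. For a finite matrix $x=[\xi_{ij}]=\sum e_{i1}(e_{11}\ot\xi_{ij})e_{1j}$, the relations \eqref{eq-Psi} give
\[
\Psi(x,x)=\sum_{i,l}\pi(e_{i1})\Big(\sum_j\Psi_S(\xi_{ij},\xi_{lj})\Big)\pi(e_{1l}).
\]
The elements $\pi(e_{ij})$ are matrix units, and the values of $\Psi_S$ are supported by $\pi(e_{11})$ on both sides. Hence $\norm{\Psi(x,x)}_r=\norm{[S(\xi_{ij})]}_p^2$. So $\frac12S$ is a $\frac{\kappa_1}2$-embedding.
\end{proof}

Together with Theorem \ref{th-cb}, this proves the ``only if'' part of Theorem \ref{th-embed}(2). For the converse, note that if $\cN$ is properly infinite, then
\begin{equation}\label{eq-square}
\L^s(\cN)\oplus\L^s(\cN)\text{ is completely isomorphic to }\L^s(\cN),\qquad1\leq s<\infty.
\end{equation}
Indeed, we can use the map $(\xi,\eta)\mapsto v_1\xi+v_2\eta$, where $v_1,v_2\in\cN$ are isometries with $v_1v_1^*+v_2v_2^*=1$. Since $\L^s(\cN^\op)$ is isometric to $\L^s(\cN)$, the relation $\cM\preceq\cN\oplus\cN^\op$ implies that $\L^s(\cM)$ is isomorphic to a complemented subspace of $\L^s(\cN)$. The proof of Theorem \ref{th-embed} is complete.

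\section{The isomorphic classification}\label{sec-class}

The case of preduals reduces to the case $p=4$ by another change of density.

\begin{lemma}\label{lem-one}
Let $\cM$ and $\cN$ have separable preduals. Suppose that $S\co\cM\to\cN$ and $Q\co\cN\to\cM$ are normal completely bounded maps with $QS=\mathrm{Id}_\cM$. Then $\L^4(\cM)$ is completely isomorphic to a subspace of $\L^4(\cN)$.
\end{lemma}

\begin{proof}
Let $C$ be the maximum of the two completely bounded norms, and put $\cN$ in standard form on a Hilbert space $H$. As a map into $\B(H)$, the map $S$ has the form $R_1\pi(\cdot)R_2$, where $\pi$ is a normal representation and $\norm{R_1}\norm{R_2}\leq C$, see \cite[Theorem 2.4]{HaM09}. Each normal state $\psi$ of $\cN$ is a vector state. Hence there is a normal state $\psi'$ of $\cM$ such that
\[
\psi(S(x)^*S(x))\leq2C^2\psi'(x^*x)\quad\text{and}\quad\psi(S(x)S(x)^*)\leq2C^2\psi'(xx^*).
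\]
In the same way, $Q$ associates a normal state $\omega'$ of $\cN$ with each normal state $\omega$ of $\cM$.

Starting from normal faithful states $\omega_0$ and $\psi_0$, put $\omega_{j+1}=\psi_j'$ and $\psi_{j+1}=\omega_j'$. Let $\omega=\sum_{j\geq0}2^{-j-1}\omega_j$ and $\psi=\sum_{j\geq0}2^{-j-1}\psi_j$. Then
\[
\norm{S(x)D_\psi^{1/2}}_2\leq2C\norm{xD_\omega^{1/2}}_2\quad\text{and}\quad\norm{D_\psi^{1/2}S(x)}_2\leq2C\norm{D_\omega^{1/2}x}_2.
\]
Heinz's inequality, applied to the two modular operators, gives
\[
\norm{D_\psi^{1/4}S(x)D_\psi^{1/4}}_2\leq2C\norm{D_\omega^{1/4}xD_\omega^{1/4}}_2.
\]
This Hilbertian estimate holds at all matrix levels. We interpolate it with the estimate in operator norm, using Kosaki's theorem \cite{Kos84}. We find that $D_\omega^{1/8}xD_\omega^{1/8}\mapsto D_\psi^{1/8}S(x)D_\psi^{1/8}$ extends to a completely bounded map from $\L^4(\cM)$ into $\L^4(\cN)$. The same construction for $Q$, with the same two states, gives a completely bounded left inverse.
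\end{proof}

\begin{proof}[Proof of Theorem \ref{th-class}]
For $p>2$, the conditions are necessary by Theorem \ref{th-embed}. For $1<p<2$, we pass to the adjoint of the (complete) isomorphism. For $p=1$, the adjoint is a normal complete isomorphism between the algebras, and we use Lemma \ref{lem-one} and Theorem \ref{th-embed}(1).

Conversely, under the stated conditions each space is (completely) isomorphic to a (completely) complemented subspace of the other. By \eqref{eq-square}, Pe{\l}czy\'nski's decomposition method applies, see \cite[Lemma 2.5 and Remark 2.6]{HaM09}.
\end{proof}

If $\cN$ is properly infinite, then $\cN\oplus\cN\preceq\cN$. So Theorem \ref{th-class} has the following consequence.

\begin{cor}
Let $\cM$ and $\cN$ be type $\mathrm{III}$ algebras with separable preduals, each isomorphic to its opposite. If $\L^p(\cM)$ and $\L^p(\cN)$ are isomorphic for one $1<p<\infty$ with $p\neq2$, then $\L^s(\cM)$ and $\L^s(\cN)$ are completely isomorphic for all $1\leq s<\infty$.
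\end{cor}

If $\cM$ is a factor, then $\cM\preceq\cN_1\oplus\cN_2$ implies $\cM\preceq\cN_1$ or $\cM\preceq\cN_2$. Indeed, let $z$ be the unit of a nonzero summand of the corner and let $E$ be the expectation. Then $E(z)$ is a positive scalar, and $x\mapsto E(z)^{-1}E(x)z$ is a normal faithful expectation from this summand onto $\pi(\cM)z$.

\begin{cor}\label{cor-inj}
Let $\cM$ be a type $\mathrm{III}$ factor with separable predual. Suppose $1<p<\infty$ with $p\neq2$.
\begin{enumerate}
\item If $\L^p(\cM)$ is isomorphic to a complemented subspace of the $\L^p$-space of an injective von Neumann algebra, then $\cM$ is injective.
\item $\L^p(\cM)$ is isomorphic to $\L^p(R_\infty)$ if and only if $\cM$ is injective and its flow of weights has an invariant normal state.
\end{enumerate}
\end{cor}

\begin{proof}
By duality, we may suppose that $p>2$. If $\cN$ is injective, then so are $\cN_\infty\oplus\cN_\infty^\op$, its corners and the ranges of conditional expectations on them. So the first assertion follows from Theorem \ref{th-embed}.

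Since $R_\infty\cong R_\infty^\op$, Theorem \ref{th-class} and the preceding observation show that $\L^p(\cM)\cong\L^p(R_\infty)$ if and only if $\cM\preceq R_\infty\preceq\cM$. This means that the preduals are completely isomorphic, and it forces $\cM$ to be injective. For injective type III factors, \cite[Theorem 1.2]{HaM09} says that this complete isomorphism exists exactly when the flow of weights has an invariant normal state.
\end{proof}

\begin{example}
Let $\Gamma$ be a free Araki--Woods factor of type III with separable predual \cite{Shl97}. It is not injective. It is solid \cite{HoR15}, which means that every diffuse subalgebra with expectation has an injective relative commutant. Every nonzero corner of $\Gamma$ is isomorphic to $\Gamma$. By considering the relative commutant of $1\ot R_\infty$, we see that neither $\Gamma\overline\ot R_\infty\preceq\Gamma$ nor $\Gamma\overline\ot R_\infty\preceq\Gamma^\op$ holds. So for $1<p<\infty$, $p\neq2$, the Banach spaces
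\[
\L^p(R_\infty),\qquad\L^p(\Gamma),\qquad\L^p(\Gamma\overline\ot R_\infty)
\]
are pairwise non-isomorphic.

If the orthogonal representation defining $\Gamma$ is weakly mixing, then $\Gamma$ is of type $\mathrm{III}_1$ and the centralizers of all its normal faithful states are injective \cite{HSV19}. In this case, neither the flow of weights nor the presence of a non-injective centralizer separates $\Gamma$ from $R_\infty$.
\end{example}

\section{Open questions}\label{sec-open}

Our proof of Proposition \ref{prop-ban} uses the reflexivity of $\L^{p/2}$, and Lemma \ref{lem-one} needs completely bounded maps. So the following case is not covered.

\begin{quest}
Does Theorem \ref{th-class}(2) hold for $p=1$ for non-injective type $\mathrm{III}$ algebras?
\end{quest}

By duality, Theorem \ref{th-embed} describes quotients and complemented subspaces when $1<p<2$. It says nothing about arbitrary subspaces in this range.

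\begin{quest}
Let $\cM$ and $\cN$ be type $\mathrm{III}$ algebras with separable preduals. Suppose $1\leq p<2$. If $\L^p(\cM)$ is isomorphic to a subspace of $\L^p(\cN)$, do we have $\cM\preceq\cN\oplus\cN^\op$?
\end{quest}

\end{document}
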